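# Positive curvature on $S^2\times S^4$ and $S^2\times\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

## Introduction

Which of the known simply connected manifolds of nonnegative sectional curvature also carry positive curvature? Grove and Ziller [GZ] supplied many test cases when they constructed nonnegatively curved metrics on all linear sphere bundles over $S^4$. The exotic spheres among these were their main concern, and positive curvature has recently been announced on all homotopy 7-spheres [HLY]. Much less is known about their other examples. In their six-dimensional family of $S^2$ bundles $M_k\to S^4$, the only member previously known to admit positive curvature is $M_{\pm1}=\mathbb{CP}^3$. The member $M_0=S^2\times S^4$ is also an instance of Hopf's problem on products. We settle this case together with a closely related one.

**Theorem A.** *The manifolds $S^2\times S^4$, $S^2\times\mathbb{CP}^2$ and $S^2\times\mathbb{RP}^4$ admit metrics of positive sectional curvature.*

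The first positively curved product, $S^2\times S^2$, was found by Brendle and Hung [BH]; see also [CGS]. It was followed by $S^2\times S^3$ ([GFL1], [Ot]), $S^3\times S^3$ [GFL2] and $S^7\times S^7$ [LP]. As far as I know, the simply connected 6-manifolds with positive curvature found so far are $S^6$, $\mathbb{CP}^3$, the flag manifolds of Wallach [Wa] and Eschenburg [Es], and $S^3\times S^3$. Theorem A adds two new homotopy types. Combined with [BH], [GFL1] and [GFL2], which are not used in its proof, it gives:

**Corollary B.** *Every product of two simply connected compact rank one symmetric spaces of total dimension at most six admits positive sectional curvature.*

The constructions in [BH], [CGS], [Ot] and [LP] perturb a nonnegatively curved metric whose flat planes can be described explicitly. We do not use such a metric. Instead we regard $S^2\times F$ as a bundle over $S^2$ with very small fibers. Positive curvature then reduces to a differential inequality for a connection and two symmetric tensors. For connection metrics, inequalities of this kind are due to Strake and Walschap [SW] and to Chaves, Derdzinski and Rigas [CDR]. Tapp [Ta] allowed the metric on the fibers to vary, as it does in the examples of [GZ]. We also let the horizontal metric vary along the fibers, a device used for circle bundles in [Ot].

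The connection is built from the cohomogeneity one actions of $\mathrm{SO}(3)$ on $S^4$ and $\mathbb{CP}^2$, the first of which also underlies [GZ]. An $\mathrm{SO}(3)$ connection produces no curvature in directions normal to the orbits. We reach these directions by a small perturbation with values in the full isometry algebra of $F$, which reduces the problem to the geometry of the level curves of $x_1x_2x_3$, respectively $x_1x_2$, on a round 2-sphere. These curves are strictly convex, except for the zero level. To handle the zero level we twist the connection, and give the base a metric whose geodesics precess according to Euler's equations.

Section 1 contains the curvature criterion, and the connection is defined in Section 2. The main estimate is proved in Section 3, and Theorem A is deduced in Section 4. Section 5 discusses what remains open.

## 1. Bundles with small fibers

Let $(F,g_F)$ be a closed manifold with positive curvature, and let $G$ be a compact Lie group of isometries of $F$. Let $g$ be a metric on the oriented sphere $S^2$ with Gauss curvature $K>0$. Fix a principal $G$ bundle over $S^2$ with a connection $\nabla$ of curvature $R^\nabla$, and let $\pi:M\to S^2$ be the associated bundle with fiber $F$. An element $C$ of the adjoint bundle defines a Killing field $C^*$ on a fiber. For a vertical vector $V$ we write
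$$\langle C,V\rangle=g_F(C^*,V).$$

Let $\mathcal T$ be the compact manifold of pairs $(X,V)$, where $V$ is a $g_F$-unit vertical vector at some $y\in M$ and $X$ is a unit vector at $\pi(y)$. We always let $Y$ be the rotation of $X$ by $\pi/2$. There is a flow on $\mathcal T$ which moves $X$ by the geodesic flow and $V$ by holonomy. We denote its derivative by a dot, so that $\langle C,V\rangle^{\textstyle\cdot}=\langle\nabla_XC,V\rangle$. Put
$$\varphi=\langle R^\nabla(X,Y),V\rangle .$$

A *vertical test* is a smooth quadratic form $v$ on the vertical bundle of $M$. It defines a function $v(V)$ on $\mathcal T$. It is essential that this function does not depend on $X$. A *horizontal test* is a smooth quadratic form $p$ on $\pi^*TS^2$. We write $\partial_V^2p$ for the second derivative of $y\mapsto p_y(X)$ along the $g_F$-geodesic of the fiber in direction $V$.

**Proposition 1.1.** *Suppose there are tests $v$ and $p$ such that*
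$$\varphi^2-\frac{\dot\varphi^2}{K}+\ddot v+\partial_V^2p>0\quad\text{on }\mathcal T.\tag{1.2}$$
*Then for small $\lambda>0$ the metric*
$$\big(\pi^*g-\tfrac12\lambda^4p\big)\oplus\lambda^2\big(g_F-\tfrac12\lambda^2v\big),$$
*written in the splitting defined by $\nabla$, has positive sectional curvature.*

*Proof.* First omit $p$, and measure all tensors in the resulting submersion metric. The O'Neill tensor $A$ is $O(\lambda)$, with horizontal derivatives $O(\lambda)$ and vertical derivatives $O(1)$. The second fundamental form of the fibers is $O(\lambda^2)$, with horizontal derivatives $O(\lambda^2)$ and vertical derivatives $O(\lambda)$.

Let $\hat V,\hat W$ be orthonormal vertical vectors, and let $V$ be the $g_F$-unit vector in the direction of $\hat V$. Then $\langle A_XY,\hat V\rangle=\pm\frac12\lambda\varphi+O(\lambda^3)$. The formulas of [ON] give, for some $c_F>0$,
$$\begin{aligned}
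R(X,Y,Y,X)&=K+O(\lambda^2), & R(X,Y,X,\hat V)&=\pm\tfrac12\lambda\dot\varphi+O(\lambda^2),\\
R(\hat V,\hat W,\hat W,\hat V)&\ge c_F\lambda^{-2}, & R(\hat V,\hat W,\hat V,X)&=O(\lambda).
\end{aligned}$$
Components with two horizontal and two vertical entries are $O(1)$.

The holonomy extension of $V$ along a horizontal geodesic is a Jacobi field of squared length $\lambda^2-\frac12\lambda^4v$. The identity $R(V,X,X,V)=|\nabla_XV|^2-\frac12(|V|^2)^{\textstyle\cdot\cdot}$ therefore yields
$$R(X,\hat V,\hat V,X)=\tfrac14\lambda^2(\varphi^2+\ddot v)+O(\lambda^4).$$

Now add $h=-\frac12\lambda^4p$. We have $h=O(\lambda^4)$ and $\nabla h=O(\lambda^3)$. Moreover $\nabla^2h=O(\lambda^3)$, except for the fiber Hessian of $h$, which is $O(\lambda^2)$. The unbounded curvature components are purely vertical, so they do not pair with $h$. Hence every curvature component changes by $O(\lambda^2)$, and $R(X,\hat V,\hat V,X)$ changes by $\frac14\lambda^2\partial_V^2p+O(\lambda^3)$.

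Diagonalizing the horizontal part of the metric on a 2-plane shows that the plane is represented by a unit bivector
$$a\,X\wedge Y+b\,X\wedge\hat V+c\,\hat W\wedge Y+d\,\hat W\wedge\hat V,\qquad bc=ad.$$
After interchanging $(X,\hat V)$ and $(Y,\hat W)$, and adjusting signs, we may assume $|c|\le|b|$. Thus $c^2\le|ad|$. The unnormalized curvature of the plane is at least
$$Ka^2-|\dot\varphi|\,|a|\,|\lambda b|+\tfrac14(\varphi^2+\ddot v+\partial_V^2p)(\lambda b)^2+c_F(d/\lambda)^2,$$
up to an error
$$O\big(\lambda^2a^2+\lambda^2|ab|+\lambda^3b^2+\lambda|ac|+\lambda|bd|+|ad|\big)=O(\lambda)\big(a^2+(\lambda b)^2+(d/\lambda)^2\big).$$
By (1.2) the main term is uniformly positive definite in $(a,\lambda b,d/\lambda)$. $\square$

## 2. Cohomogeneity one actions and the connection

**The fiber.** From now on $(F,G,k)$ is either $(S^4,\mathrm{SO}(5),3)$ or $(\mathbb{CP}^2,\mathrm{PSU}(3),2)$, with the standard metric on $F$. In the first case $S^4$ is the unit sphere in the traceless symmetric $3\times3$ matrices, and $\mathrm{SO}(3)\subset G$ acts by conjugation. In the second case $\mathrm{SO}(3)$ acts by real matrices. Both orbit spaces are intervals. A tangent vector is called *normal* if it is orthogonal to the $\mathrm{SO}(3)$ orbit.

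**Lemma 2.1.** *There is an $\mathrm{SO}(3)$ equivariant harmonic polynomial map $x\mapsto H_x$ from $\mathbb R^3$ to $\mathfrak g$, homogeneous of degree $k$, with the following property. For each normal unit vector $V$, the polynomial $P_V(x)=\langle H_x,V\rangle$ equals $x_1\cdots x_k$ in suitable orthonormal coordinates.*

*Proof.* For $V\in T_yS^4$, the cubic $\det(x,yx,Vx)$ depends linearly on $y\wedge V\in\mathfrak{so}(5)$. Let $P_V$ be its harmonic part. If $V$ is normal, then $y$ and $V$ commute and can be diagonalized simultaneously. The cubic is then $\pm\sqrt3\,x_1x_2x_3$.

For $\mathbb{CP}^2$, represent $V$ by Hermitian orthonormal vectors $y,V\in\mathbb C^3$. The functional $\langle\,\cdot\,,V\rangle$ corresponds to $U=Vy^*-yV^*\in\mathfrak{su}(3)$, whose eigenvalues are $0,\pm i$. Let $P_V(x)=x^t(\operatorname{Im}U)x$. If $V$ is normal, then $\operatorname{Re}U=0$, so $\operatorname{Im}U$ has eigenvalues $0,\pm1$.

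In both cases we finish by rescaling. $\square$

**The base.** Let $W_1,W_2,W_3$ be the standard Killing fields of the unit sphere. Define a symmetric matrix $I$ by $I\nu=(\nu_1+\nu_3,\ \nu_3,\ \nu_1+\nu_2)$. For small $\sigma>0$ we use the classical Poisson sphere, given by
$$g^{-1}=\sum_iW_i\otimes W_i+\sigma\sum_{i,j}I_{ij}\,W_i\otimes W_j .$$
Then $K=1+O(\sigma)$ and $\dot K=O(\sigma)$. The functions $\nu_i=g(W_i,X)$ have the Poisson brackets of $\mathfrak{so}(3)$. Along unit speed geodesics they therefore satisfy
$$|\nu|=1+O(\sigma),\qquad \dot\nu=\pm\sigma E(\nu),\qquad E(\nu)=\nu\times I\nu,$$
where the sign depends only on conventions. We regard $E$ as a vector field on $\mathbb R^3$ and put $\kappa=\nu_3$.

**Lemma 2.2.** *The functions $\kappa$, $E\kappa$, $E^2\kappa$ have no common zero on the unit sphere. There are a quadratic form $Q$ and a number $c_0>0$ with $\kappa^2+E^2Q\ge c_0$ near the unit sphere.*

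*Proof.* We have $E\kappa=\nu_1\nu_3-\nu_2(\nu_1+\nu_3)$. Hence $\kappa=E\kappa=0$ only at $\pm(1,0,0)$ and $\pm(0,1,0)$. At these four points $(\nu_1-\nu_2)E^2\kappa=1$. For small $t>0$ the form $Q_1=\kappa^2+t\kappa(\nu_1-\nu_2)$ thus has $E^2Q_1>0$ on the circle $\kappa=0$. A small positive multiple of $Q_1$ serves as $Q$. $\square$

**The connection.** Consider the Euclidean bundle $B=\mathbb Re\oplus TS^2$, with the connection $\nabla^0$ induced by the Levi-Civita connection of $g$. Extend its oriented frame bundle to a principal $G$ bundle. Since $B$ is trivial, $M$ is diffeomorphic to $S^2\times F$.

For $Z\in TS^2$ let $\Lambda_Z\in\mathfrak{so}(B)$ be given by $\Lambda_Zw=\langle e,w\rangle Z-\langle Z,w\rangle e$. Let $J\in\mathfrak{so}(B)$ annihilate $e$ and rotate $TS^2$ by $\pi/2$, and put $H=H_e$. Then
$$\begin{gathered}[J,\Lambda_X]=\Lambda_Y,\qquad[J,\Lambda_Y]=-\Lambda_X,\qquad[\Lambda_X,\Lambda_Y]=J,\\ [J,H]=0,\qquad(\operatorname{ad}_{\Lambda_X}^2+\operatorname{ad}_{\Lambda_Y}^2)H=-k(k+1)H.\end{gathered}\tag{2.3}$$
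The last identity holds because $H_x$ is a spherical harmonic of degree $k$.

We use three small parameters $r,\eta,\tau$, to be chosen in this order, and set
$$\sigma=r\eta,\qquad\delta=\eta^3 .$$
The connection is $\nabla=\nabla^0+\eta\Gamma$, where
$$\Gamma(X)=\Lambda_X+\tau\kappa J+\tau^2\Big(\delta\kappa H-\frac{[\Lambda_Y,H]}{k(k+1)}\Big).\tag{2.4}$$
Since $\kappa$ and $Y$ are linear in $X$, this is a smooth 1-form with values in the adjoint bundle.

A prime will denote $\eta^{-1}$ times the derivative along the flow. If $C$ is $\nabla^0$-parallel along the geodesic, then $\langle C,V\rangle'=\langle[\Gamma(X),C],V\rangle$. Introduce the following functions on $\mathcal T$:
$$z=\tau^{-2}\langle J,V\rangle,\qquad a=\tau^{-1}\langle\Lambda_X,V\rangle,\qquad \xi=\langle\Lambda_Y,V\rangle,$$
$$f=P_V(e),\qquad f_1=(dP_V)_e(X),\qquad\omega=(dP_V)_e(Y).$$
By equivariance, $(dP_V)_e(Z)=\langle[\Lambda_Z,H],V\rangle$. From (2.3) we obtain
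$$[\Gamma(X),J]=-\Lambda_Y-\frac{\tau^2}{k(k+1)}[\Lambda_X,H],$$
which is again $\nabla^0$-parallel. Bracketing once more with $\Gamma(X)$ gives the basic equation
$$z''=-z+f+\kappa(a+\delta\omega)+O(\tau).\tag{2.5}$$

## 3. The model inequality

If $z$, $z'$ and $a$ stay bounded as $\tau\to0$, then $V$ becomes normal and $a$ becomes constant along the flow. In this section we study the resulting limit system.

Let $\mathcal Q\to S^2$ be the bundle of polynomials $P$ on the fibers of $B$ which equal $x_1\cdots x_k$ in some orthonormal coordinates. Let $\hat{\mathcal Q}$ be the space of pairs $(X,P)$ over the same point, with $|X|=1$. The geodesic flow and the connection $\nabla^0+\eta\Lambda$ define a flow on $\hat{\mathcal Q}$.

In parallel coordinates adapted to $P$, the vector $e=(x_1,x_2,x_3)$ satisfies $e'=X$ and $e''=-e$, while $Y$ is constant. Put
$$f=P(e)=x_1\cdots x_k,\qquad \omega=dP_e(Y),\qquad\rho^2=f^2+f'^2+\omega^2 .$$
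Since $f'=dP_e(X)$, both $f$ and $\rho$ are functions on $\mathcal Q$. Note also that $\nu'=\pm rE(\nu)$.

Adjoin three real variables $z,z',a$, and extend the derivative by
$$z''=-z+f+\kappa(a+\delta\omega),\qquad a'=0.\tag{3.1}$$
A *model test* is a polynomial of degree at most two in $z$ and the functions $m_i=\nu_ia$, with coefficients in $C^\infty(\mathcal Q)$. We write $m=m_3=\kappa a$ and
$$N^2=\rho^4f^2+\rho^6f'^2+\rho^2z'^2+a^2+\delta^2 .$$

**Proposition 3.2.** *There are $r,c>0$ such that, for every sufficiently small $\eta$, some model test $u$ satisfies*
$$\tfrac18z^2+u''\ge cN^2 .$$

We first collect the properties of $f$ that will be needed. Let $\mathcal Z=\{f=f'=0,\ \rho>0\}\subset\hat{\mathcal Q}$, and define
$$L\psi=\omega^2\psi''-2\omega\omega'\psi'+(2\omega'^2-\omega\omega''+\omega^2)\psi .$$
Where $\omega\neq0$, this equals $\omega^3\big((\psi/\omega)''+\psi/\omega\big)$.

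**Lemma 3.3.**

(a) *$|f|\le C\rho^2$ and $|(\rho^2)'|\le C\rho$. Near $\{\rho=0\}$ we have $(\rho^2)''\ge1$.*

(b) *$\rho^2|f''|\le C(|f|+\rho|f'|)$.*

(c) *$f^2\le C\rho^2(f'^2-ff'')$.*

(d) *The flow is tangent to $\mathcal Z$, the differentials of $f$ and $f'$ are independent along $\mathcal Z$, and $(\frac14\rho^2-\rho)''\ge\frac12$ on $\mathcal Z$.*

(e) *$Lf=O(f^2+f'^2)$ on compact subsets of $\{\rho>0\}$.*

*Proof.* The function $\rho$ vanishes exactly where two of $x_1,\dots,x_k$ vanish, say $x_1$ and $x_2$. Near such a point $\rho^2=x_1^2+x_2^2$ up to terms of order four, and $x_1'^2+x_2'^2$ is close to 1. This gives (a). Together with the identity
$$f'^2-ff''=kf^2+\sum_{i\le k}x_i'^2\,(f/x_i)^2,$$
it also gives (c).

On $\mathcal Z$ the point $e$ moves along a coordinate circle, say $x_1=0$. Here $\omega=\pm x_2\cdots x_k\ne0$, and the first two claims of (d) follow. Moreover $\rho=|\omega|\le1$, $\rho''=-(k-1)^2\rho$ and $\rho'^2+(k-1)^2\rho^2=1$. Hence
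$$(\tfrac14\rho^2-\rho)''=\tfrac12\rho'^2+(k-1)^2\rho(1-\tfrac12\rho)\ge\tfrac12 .$$

Near this part of $\mathcal Z$ we have $f/\omega=\pm x_1(1+\epsilon)$, where $\epsilon$ is smooth and vanishes on $\mathcal Z$. So do $\epsilon'$, $\epsilon''$, $x_1$ and $x_1'$. Since $x_1''=-x_1$, this proves (e).

Away from $\{\rho=0\}$, (b) follows from (d), since $f''$ vanishes on $\mathcal Z$. Near $x_1=x_2=0$, the function $f$ is a nonvanishing smooth multiple of $f_0=x_1x_2$, so it suffices to treat $f_0$. For this we use $f_0''=2x_1'x_2'-2f_0$ and
$$(x_1^2+x_2^2)\,x_1'x_2'=f_0'\,(x_1x_1'+x_2x_2')-f_0\,(x_1'^2+x_2'^2).\qquad\square$$

We will control one quantity after another by tests of decreasing size, in the spirit of hypocoercivity [Vi]. The following notion keeps track of the constants.

Fix $r\le1$. A function $q$ on $\hat{\mathcal Q}\times\mathbb R^3$, depending on $\eta$, is *negligible* if for each $\theta>0$ there is a constant $C_\theta$ such that, for all small $\eta$, some model test $u$ satisfies
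$$q\le u''+C_\theta z^2+\theta N^2 .$$
The following rules are immediate.

- Negligible functions form a convex cone, which contains $z^2$ and $\pm u''$ for all model tests $u$.
- If for each $\theta>0$ the function $q-\theta N^2$ is bounded above by a negligible function, then $q$ is negligible.
- If $q^2$ is negligible, then so is $|q|N$.

Proposition 3.2 follows once we show that $N^2$ is negligible for small $r$: take $\theta=\frac12$ and rescale $u$.

In the rest of this section, constants are independent of $\eta$, and $o(\cdot)$ refers to $\eta\to0$. A *cutoff* is a smooth function $\chi(f,\rho)\ge0$ supported in $\{\rho>0\}$. On the support of a cutoff, $f$, $f'$, $f''$ and $f'''$ are $O(N)$, by Lemma 3.3(d).

The forcing term in (3.1) cannot be used in a test, because $\kappa\omega$ depends on $X$. We replace it by
$$\psi=f+m+\delta\,dP_e(JW_3)=f+\kappa(a+\delta\omega)-\delta\kappa^\perp f',\qquad\kappa^\perp=g(W_3,Y).$$
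The $j$-th derivative of $\kappa^\perp$ is $O(\eta^{-j})$. Since $\delta=\eta^3$, we obtain
$$\begin{aligned}
\psi&=f+m+O(\rho\delta),\\
\psi'&=f'+O(r|a|+\delta+\eta^2|f'|),\\
\psi''&=f''+O(r|a|+\delta+\eta|f'|+\eta^2|f''|),
\end{aligned}\tag{3.4}$$
with constants independent of $r$. By Lemma 3.3(b), the functions $\rho^2\psi$, $\rho^3\psi'$ and $\rho^4\psi''$ are $O(N)$.

**Lemma 3.5.** *The functions $\rho^2z'^2$, $\rho^4\psi^2$ and $\rho^6\psi'^2$ are negligible.*

*Proof.* We have $z''+z=\psi+O(\delta|f'|)$. Since $\rho^3|f'|\le N$ and $\delta\le N$,
$$\rho^2\delta|f'|\le C\delta N^{2/3}\le C\delta^{2/3}N=o(N).$$
Using Lemma 3.3(a) and the bounds above, we find
$$\begin{aligned}
(\rho^2z^2)''&=2\rho^2z'^2+O(z^2+|z|N),\\
(\rho^4z\psi)''&=\rho^4\psi^2+O\big((|z|+\rho|z'|)N\big)+o(N^2),\\
(\rho^6\psi^2)''&=2\rho^6\psi'^2+O(\rho^2|\psi|N).
\end{aligned}$$
The three assertions follow in this order. $\square$

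The next step uses the convexity of the level curves of $f$, expressed by Lemma 3.3(c).

**Lemma 3.6.** *If $r$ is small enough, then $a^2$ is negligible.*

*Proof.* We first show that for every cutoff $\chi$ the function
$$\chi\,\big(m^2-C_1\rho^2(r^2a^2+\delta^2)\big)\tag{3.7}$$
is negligible, where $C_1$ is independent of $\chi$ and $r$.

The difference between $(\chi\rho^2f\psi)''$ and $\chi\rho^2f\psi''$ is supported in $\operatorname{supp}\chi$ and is $O((|\psi|+|\psi'|)N)$. Thus $-\chi\rho^2f\psi''$ is negligible by Lemma 3.5. On $\operatorname{supp}\chi$, Lemma 3.3(c) and (3.4) give
$$\begin{aligned}
f^2&\le C\rho^2\big(-f\psi''+\psi'^2\big)+C\rho^2(\psi'^2+r^2a^2+\delta^2)+o(N^2),\\
m^2&\le C(f^2+\psi^2+\rho^2\delta^2),
\end{aligned}$$
with constants independent of $\chi$ and $r$. This proves the claim about (3.7).

The error $\rho^2\delta^2$ in (3.7) is small compared with $N^2$ where $\rho$ is small, and also where $f$ is bounded away from zero. We use (3.7) only in these regions, and cover the rest with another test.

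Let $\rho_1>0$ be small. Choose a smooth function $\beta$ which is constant on $[0,\rho_1]$ and equals the identity on $[2\rho_1,\infty)$, with first derivative bounded by $C$ and second derivative bounded by $C/\rho_1$. Put $w=\frac14\rho^2-\beta(\rho)$. Then
$$|w|+|w'|\le C,\qquad|w''|\le C/\rho,\qquad m^2w''\le(m^2w)''+Cra^2 .$$
Here and below $C$ is independent of $\rho_1$ and $r$.

By Lemma 3.3(a) and (d), there is $b_1>0$ such that $w''\ge\frac14$ on $\{\rho\le\rho_1\}$ and on $\{\rho\ge2\rho_1,\ |f|\le b_1,\ |f'|\le b_1\}$. For $0<b_2<b_1$, choose a cutoff $\chi\le1$ which equals 1 on $\{\rho_1\le\rho\le2\rho_1\}\cup\{|f|\ge b_2\}$ and is supported in $\{0<\rho\le3\rho_1\}\cup\{|f|\ge b_2/2\}$. Let
$$\Omega=\{\rho\ge2\rho_1,\ |f|\le b_2,\ |f'|\ge b_1\}.$$
Then everywhere
$$\tfrac14m^2\le m^2w''+C\rho^{-1}\chi m^2+C\rho^{-1}\mathbf 1_\Omega\, m^2 .$$

Apply (3.7) to the cutoff $\chi/\rho$. It bounds the second term on the right by a negligible function plus $Cr^2a^2+C\rho\chi\delta^2$. Since $N\ge(b_2/2)^3$ where $|f|\ge b_2/2$, we have $\rho\chi\delta^2\le3\rho_1N^2+o(N^2)$.

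On $\Omega$ we have $m^2\le C(\psi^2+b_2^2+\delta^2)$ and $N\ge\rho_1^3b_1$. For sufficiently small $b_2$, the third term is therefore bounded by a negligible function plus $\rho_1N^2$.

Since $\rho_1$ is arbitrary, $m^2-Cra^2$ is negligible. Finally, Lemma 2.2 gives
$$m^2+r^{-2}Q(m_1,m_2,m_3)''=(\kappa^2+E^2Q)\,a^2\ge c_0a^2 .$$
Hence $(c_0-Cr)a^2$ is negligible, which proves the lemma. $\square$

It remains to deal with the zero level of $f$. This is the purpose of the term $\delta\kappa H$ in (2.4).

**Lemma 3.8.** *If $r$ is small enough, then $\delta^2$ is negligible.*

*Proof.* Put $h=\kappa+\kappa''=\kappa+r^2E^2\kappa$, which is an odd polynomial in $\nu$. Fix $r$ so small that Lemma 3.6 applies and that $h$, $Eh$, $E^2h$ have no common zero near the unit sphere. This is possible by Lemma 2.2. Then $h^2+h'^2+h''^2$ has a positive lower bound independent of $\eta$.

Let $\chi$ be a cutoff supported in $\{\rho>|f|\}$, and put $b=|f|+|f'|$. All estimates up to the last paragraph of the proof are on $\operatorname{supp}\chi$, where $b=O(N)$.

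Where $\rho>|f|$, the kernel of $dP_e$ in $TS^2$ is spanned by a unit vector $\tilde X$, unique up to sign. If $\Phi$ is a smooth function on $\hat{\mathcal Q}$ which is even in $X$, then $\tilde\Phi(P)=\Phi(\tilde X,P)$ is a smooth function on this part of $\mathcal Q$. The difference $\tilde\Phi-\Phi$ vanishes on $\mathcal Z$, and so do its derivatives along the flow. The flow and the functions $\Phi$ used below are smooth uniformly in $\eta$. By Lemma 3.3(d), therefore,
$$\tilde\Phi^{(j)}=\Phi^{(j)}+O(\eta^{-2}b),\qquad j\le2.\tag{3.9}$$
These errors will be harmless, since $\delta\eta^{-2}bN=O(\eta N^2)$.

We have $L(\kappa\omega)=\omega^3h$. Together with Lemma 3.3(e), this gives
$$L\psi=\delta\omega^3h+O(b^2+|a|)+o(N).$$
Also $\omega^2\psi''=L\psi+O(|\psi|+|\psi'|)$. Applying (3.9) to the even function $\Phi=h\omega^3$, we get
$$(\delta\chi\psi\tilde\Phi)''=\chi\delta^2h^2\omega^4+O\big((|\psi|+|\psi'|+|a|)N\big)+o(N^2).$$
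By Lemmas 3.5 and 3.6, $\chi\delta^2h^2\omega^4$ is negligible. Now $\omega^2+f'^2$ is bounded below on $\operatorname{supp}\chi$, and $\delta^2f'^2=o(N^2)$. Hence $\chi\delta^2h^2$ is negligible for every such $\chi$.

For $j=0,1$ put $\Phi_j=(h^{(j)})^2$, which is even in $X$. Then (3.9) gives
$$(\delta^2\chi\tilde\Phi_j)''=2\chi\delta^2(h^{(j+1)})^2+O(\delta|h^{(j)}|N)+o(N^2).$$
The error term is controlled by the previous step, applied to a cutoff which equals 1 on $\operatorname{supp}\chi$. Thus $\chi\delta^2h'^2$ is negligible, and then so is $\chi\delta^2h''^2$. By the choice of $r$, it follows that $\chi\delta^2$ is negligible.

Where $|f|$ is bounded below, $\delta^2=o(N^2)$. Therefore $\chi\delta^2$ is negligible for an arbitrary cutoff $\chi$. Finally, by Lemma 3.3(a) there is a cutoff with $\delta^2\le(\delta^2\rho^2)''+C\chi\delta^2$. $\square$

*Proof of Proposition 3.2.* By (3.4), for small $\eta$,
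$$N^2\le C(\rho^4\psi^2+\rho^6\psi'^2+\rho^2z'^2+a^2+\delta^2).$$
The right side is negligible by Lemmas 3.5, 3.6 and 3.8. $\square$

## 4. Proof of Theorem A

Fix $r$ and $c$ as in Proposition 3.2, and return to the functions on $\mathcal T$ defined in Section 2. Put
$$\Theta^2=1+z^2+z'^2+a^2,\qquad D=\eta^4f^2+\eta^6f_1^2+\eta^2\delta^2 .$$
The constants $C$ and $C_i$ below are independent of $\eta$ and $\tau$. The constants in terms such as $O(\tau\Theta)$ may depend on $\eta$.

**Comparison with the model.** From (2.3) and (2.4) we obtain
$$\tau^2z'=-\xi+O(\tau^2),\qquad\xi'=\tau^2(z-\kappa a)+O(\tau^2),\qquad a'=\kappa\xi+O(\tau).$$
The error terms keep their order when differentiated. Thus $\xi,\xi',\xi''=O(\tau^2\Theta)$ and $a',a''=O(\tau\Theta)$.

Now define
$$m_i=\tau^{-1}\langle\Lambda_{W_i},V\rangle=\nu_ia+\tau^{-1}g(W_i,Y)\,\xi .$$
Like $z$, these functions are linear in $V$ and independent of $X$, so they may be used in vertical tests. They satisfy
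$$m_i^{(j)}=\nu_i^{(j)}a+O(\tau\Theta),\qquad j\le2.\tag{4.1}$$

**Lemma 4.2.** *For small $\eta$ there is a vertical test $v_0$ with*
$$\tau^{-4}\Big(\varphi^2-\frac{\dot\varphi^2}K\Big)+v_0''\ \ge\ \tfrac14z^2+\eta^4(z'^2+a^2)-C_2D-O(\tau\Theta^2).$$

*Proof.* The curvature of $\nabla$ is
$$R^\nabla(X,Y)=-KJ+\eta\,d\kappa(X,Y)\,(\tau J+\tau^2\delta H)+\eta^2[\Gamma(X),\Gamma(Y)],$$
where $\kappa$ is regarded as a 1-form. By (2.3) this gives
$$\tau^{-2}\varphi=-(K-\eta^2)z-\eta^2(f+\kappa a)+\eta\delta S+O(\tau\Theta).$$
Here $S$ collects the terms of order $\tau^2$ that come from $\delta\kappa H$, and $S$ and $\dot S$ are bounded independently of $\eta$ and $\tau$. Differentiating,
$$\tau^{-2}\dot\varphi=-\dot Kz-\eta(K-\eta^2)z'-\eta^3(f_1+\kappa'a)+\eta\delta\dot S+O(\tau\Theta).$$
Since $K-1$ and $\dot K$ are $O(\eta)$, it follows that
$$\tau^{-4}(\varphi^2-\dot\varphi^2/K)\ge\tfrac12z^2-C(\eta^2z'^2+\eta^4a^2+D)-O(\tau\Theta^2).$$

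By (2.5), (4.1) and Lemma 2.2, the following inequalities hold up to $O(\tau\Theta^2)$:
$$\begin{aligned}
(z^2)''&\ge2z'^2-C|z|\,(|z|+|f|+|a|+\delta),\\
\big(2zm_3+r^{-2}Q(m_1,m_2,m_3)\big)''&\ge\tfrac12c_0a^2-C(z^2+z'^2+f^2+\delta^2).
\end{aligned}$$
Let $v_0$ be $C_3\eta^2$ times the first test plus $C_4\eta^4$ times the second. Choose $C_3$ large, then $C_4$ large, and then $\eta$ small. $\square$

**The vertical test.** Let $s:F\to[0,\ell]$ be the distance from one singular orbit. It is $\mathrm{SO}(3)$ invariant, and hence defines a function on $M$. Where $0<s<\ell$, put $n=ds(V)$ and consider the map $y\mapsto P_{\partial_s(y)}\in\mathcal Q$ provided by Lemma 2.1.

Take the model test $u$ of Proposition 3.2. Pull its coefficients back by this map, and multiply its terms by powers of $n$ so that it becomes a quadratic form in $z,m_1,m_2,m_3,n$. Finally multiply by a smooth function $\zeta(s)\in[0,1]$ which is supported in $(0,\ell)$ and equals 1 on $[\ell/8,7\ell/8]$. The result is a vertical test $v_1$.

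The holonomy of $\nabla^0+\eta\Lambda$ preserves $s$ and $n$, and commutes with the map to $\mathcal Q$. The connection $\nabla$ differs from it by $O(\tau)$ in every $C^j$ norm. In view of (2.5) and (4.1), $v_1''$ is thus computed by the rules of the model, up to $O(\tau\Theta^2)$. The only difference is that $f$ and $\omega$ in (2.5) are evaluated on $V$ instead of $n\,\partial_s$.

**The horizontal test.** The vertical test $v_1$ vanishes near the singular orbits, and we use $p$ to carry positivity there. The function $\cos(\pi s/\ell)$ is smooth on $F$. Let $Z$ be its gradient along the fibers, and define
$$p_1(X)=\eta^4P_Z(e)^2\,|X|^2+\eta^6(dP_Z)_e(X)^2+\eta^2\delta^2|Z|^2|X|^2 .$$
This is a smooth horizontal test.

Suppose $V$ is normal. Then $Z$ is tangent to the fiber geodesic in direction $V$. The polynomial $P_V$ is constant along this geodesic, because its values are inner products of the velocity with Killing fields. Hence $p_1=(\pi/\ell)^2\sin^2(\pi s/\ell)\,D$ along the geodesic, and
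$$\partial_V^2p_1=2(\pi/\ell)^4\cos(2\pi s/\ell)\,D .$$
We can therefore choose $C_5$ such that, for normal $V$,
$$C_5\,\partial_V^2p_1-C_2D\ \ge\ \begin{cases}D,&s\notin[\ell/8,7\ell/8],\\-C_6D,&s\in[\ell/8,7\ell/8].\end{cases}\tag{4.3}$$

**The choice of $\eta$.** In the model we have $f_1=f'$, and we claim that $D=o(N^2)$ as $\eta\to0$. Clearly $\eta^2\delta^2=o(N^2)$. If $\rho\ge\eta^{3/4}$, then
$$\eta^4f^2+\eta^6f'^2\le\eta\,(\rho^4f^2+\rho^6f'^2).$$
If $\rho\le\eta^{3/4}$, then $|f|\le C\rho^2$ and $|f'|\le\rho$ give
$$\eta^4f^2+\eta^6f'^2\le C\eta^7=C\eta\delta^2 .$$
This proves the claim. Fix $\eta$ so small that Proposition 3.2 and Lemma 4.2 apply, and that $(C_6+1)D\le cN^2$.

**The choice of $\tau$.** Put
$$v=\tau^4\eta^{-2}(v_0+v_1),\qquad p=\tau^4C_5\,p_1 .$$
Since $\ddot v=\eta^2v''$, Lemma 4.2 shows that $\tau^{-4}$ times the left side of (1.2) is at least
$$\tfrac18z^2+\eta^4(z'^2+a^2)+\big(\tfrac18z^2+v_1''\big)+\big(C_5\,\partial_V^2p_1-C_2D\big)-O(\tau\Theta^2).\tag{4.4}$$
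Suppose that (4.4) is nonpositive at a sequence of points of $\mathcal T$ with $\tau\to0$. After passing to a subsequence, the points converge, and either $(z,z',a)$ converges or $\Theta\to\infty$.

In the first case $\langle J,V\rangle$, $\langle\Lambda_X,V\rangle$ and $\xi$ tend to zero, so the limit vector $V$ is normal. If $0<s<\ell$, we may assume $V=\partial_s$, because (4.4) is even in $V$. By Proposition 3.2 the first bracket then has a limit of at least $\zeta cN^2$. Near the singular orbits $v_1=0$, so this bracket is nonnegative there. By (4.3) and the choice of $\eta$, the limit of (4.4) is at least $D\ge\eta^2\delta^2>0$. This is a contradiction.

In the second case divide (4.4) by $\Theta^2$, and assume that $(z,z',a)/\Theta$ converges to a unit vector. The quantities $n$, $f$, $\omega$, $D$ and $\partial_V^2p_1$ are bounded, so they do not contribute to the limit. The part of the model expression $\frac18z^2+u''$ which is quadratic in $(z,z',a)$ is nonnegative, by Proposition 3.2. Hence the first bracket, divided by $\Theta^2$, has a nonnegative limit. The limit of the whole expression is at least $\min(\frac18,\eta^4)>0$, which is again a contradiction.

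Thus (1.2) holds for small $\tau$. By Proposition 1.1, $S^2\times S^4$ and $S^2\times\mathbb{CP}^2$ admit positive sectional curvature.

Finally, the antipodal map of $S^4$ commutes with $G$, and so it induces a free involution of $M$ which preserves the connection. Since (1.2) is affine in $(v,p)$, we may average the tests over this involution. The resulting metric descends to $S^2\times\mathbb{RP}^4$. $\square$

## 5. Remarks and open problems

The parameters were chosen in the order $r,\eta,\tau,\lambda$, partly by compactness arguments, so the proof gives no explicit pinching constant. Because of the horizontal test $p$, the projection to $S^2$ is only approximately a Riemannian submersion. This test was needed only near the singular orbits.

**Problem 5.1.** *Do $S^2\times S^4$ and $S^2\times\mathbb{CP}^2$ admit positively curved metrics for which the projection to $S^2$ is a Riemannian submersion?*

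Theorem A adds only one member of the Grove–Ziller family $M_k$ to the positively curved manifolds. The construction uses the fibration of $M_0$ over $S^2$ in an essential way, and it says nothing about the remaining members. Since the $M_k$ realize infinitely many cohomology rings [GZ, 3.9], a positive answer to the following question would give infinitely many positively curved homotopy types in an even dimension.

**Problem 5.2.** *Do infinitely many of the $S^2$ bundles $M_k\to S^4$ admit positive sectional curvature?*
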